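\documentclass{amsart}
\usepackage{amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dv}{\partial^v}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Higher torsion invariants without the transfer axiom}
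\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the real characteristic classes of unipotent smooth bundles which satisfy Igusa's additivity axiom and are doubled when the fiber is multiplied by $S^2$. They are the sums of higher Franz--Reidemeister torsion classes and transfers of stable characteristic classes. The result holds in every positive degree and for all local systems with finite holonomy, with no condition on the fundamental group of the base or the fiber. It implies the higher Cheeger--M\"uller theorem for these local systems. We also show that if such a class is defined on all bundles, unipotent or not, then it is a transfer. Here the holonomy may be arbitrary.
\end{abstract}

\maketitle

\section*{Introduction}

There are three constructions of higher torsion for smooth bundles: the Morse theoretic one of Igusa and Klein \cite{I1}, the analytic one of Bismut and Lott \cite{BL} and the homotopy theoretic one of Dwyer, Weiss and Williams \cite{DWW}. For trivial coefficients they have been compared \cite{BDKW,PZZ} by means of the following theorem.

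\begin{theorem}[Igusa \cite{I3}]\label{thm:igusa}
The characteristic classes of unipotent smooth bundles in degree $4k>0$ which satisfy the additivity and transfer axioms form a two dimensional space. A basis is given by the higher Franz--Reidemeister (FR) torsion and the Miller--Morita--Mumford class.
\end{theorem}

The closest later result concerns twisted coefficients.

\begin{theorem}[Ohrt \cite{Oh}]\label{thm:ohrt}
Consider a characteristic class, in positive even degree, of smooth bundles with a local system of finite holonomy. Suppose that it satisfies additivity, transfer and four axioms on the coefficients (triviality, additivity, induction and continuity). Then, on bundles with simple fiber and with $\pi_1B$ finite, it is a linear combination of the twisted FR torsion and the twisted Miller--Morita--Mumford class.
\end{theorem}

The transfer axiom prescribes the invariant of every linear sphere bundle over the total space. We keep only the case of the trivial $S^2$ bundle,
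\[
\tau(E\times S^2)=2\tau(E),
\]
and call it \emph{stability}. The paper has three aims.
\begin{enumerate}
\item To classify the additive stable classes, in all positive degrees.
\item To do so for each finite local system separately, without axioms on the coefficients and without the hypotheses of Theorem \ref{thm:ohrt} on base and fiber.
\item To find what remains when the unipotence condition is dropped.
\end{enumerate}
All three are met by the following statement (Theorem \ref{thm:main} below).

\begin{theorem}
Let $V$ be a representation of a discrete group $G$, where either $G$ is finite or $V=0$. Consider smooth bundles $F\to E\to B$ with closed oriented fibers and a map $E\to BG$ such that $H_*(F;V)$ is unipotent. Every additive stable characteristic class of such bundles in degree $m>0$ has a unique expression
\[
\tau(E)=tr^E_B(c(E))+\tau_w(E).
\]
Here $c\in H^m(BG\times BSO;\RR)$, and $\tau_w$ is a real linear combination of higher FR torsion classes twisted by Galois conjugates of irreducible constituents of $V$.
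\end{theorem}

For $G=1$ and $V=\CC$ it follows that odd torsion is unique without the transfer axiom, and that the even invariants of degree $4k$ form a space whose dimension is the number of partitions of $k$. Theorem \ref{thm:igusa} is a short corollary. For finite $G$ we deduce that analytic torsion and FR torsion satisfy the expected comparison formula for every flat bundle with finite holonomy and unipotent fiber homology. Puchol, Zhang and Zhu \cite{PZZ} proved this formula for trivial coefficients and under the hypotheses of Theorem \ref{thm:ohrt}, and Fu and Zhang \cite{FZ} proved it for finite holonomy in $GL_n(\QQ)$. A Morse theoretic approach is pursued in \cite{BiG,PY}. For $V=0$ the theorem characterizes the Becker--Gottlieb transfer in real cohomology. Unlike the characterizations of the stable transfer map in \cite{BS,KW}, it uses no general product axiom. We do not treat infinite $G$ with $V\ne0$.

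The extension to fibers with boundary, and the plan of simplifying a bundle by fiberwise mapping cones, come from \cite{I3}, where the final steps are credited to J.~R.~Klein and E.~B.~Williams. Two difficulties are new. Without the transfer axiom the vertical tangent bundle cannot be discarded. With twisted coefficients, the part of the homology not seen by $V$ has uncontrolled monodromy. For both reasons one cannot simply attach constant cells. In Section \ref{sec:reduction} we prove two splitting principles which, after a cohomologically injective base change, reduce any bundle to one whose handles all have the same index. Such bundles are described by Waldhausen's manifold approach \cite{W1}. In Section \ref{sec:unique} we count their invariants using theorems of Kostant and Borel. This use of Borel's vanishing theorem follows \cite{FH,ERW}.

\section{Preliminaries}

We fix an integer $m\ge1$, a discrete group $G$ and a finite dimensional complex representation $V$ of $G$. We are always in one of two cases:
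\begin{itemize}
\item the \emph{finite case}: $G$ is finite and $V\neq0$;
\item the \emph{unrestricted case}: $G$ is arbitrary and $V=0$.
\end{itemize}
Cohomology has real coefficients unless others are shown.

A \emph{$G$-bundle} is a smooth bundle $F\to E\to B$ of compact manifolds, with orientable vertical tangent bundle $T^vE$, together with a principal $G$-covering of $E$. Fibers may be empty or disconnected. Corners are rounded without comment. We write $\dv E$ for the vertical boundary and $DE$ for the fiberwise double. A $G$-bundle is \emph{admissible} if the local system $H_*(F;V)$ on $B$ is unipotent, that is, has a finite filtration with constant quotients. In the unrestricted case this is no condition. For $G=1$, $V=\CC$ it is the condition of \cite{I3}.

In the finite case let $\cO\subset A$ be the images of $\ZZ G\subset\QQ G$ in $\operatorname{End}(V)$, so that $\QQ G=A\times A'$. Let $\Xi$ be the set of irreducible complex representations which factor through $A$. These are the Galois conjugates of the constituents of $V$, and $\Xi$ is closed under duals. Galois conjugation preserves unipotence. So admissibility is equivalent to the unipotence of $H_*(F;A)$, and to that of $H_*(F;\rho)$ for all $\rho\in\Xi$.

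Unipotence passes to subquotients and extensions. By Poincar\'e duality, $\dv E$ and $DE$ are therefore admissible when $E$ is. By Mayer--Vietoris, if three corners of a fiberwise homotopy pushout square are admissible then so is the fourth.

We write $tr^E_B:H^*(E)\to H^*(B)$ for the transfer \cite{BG}. It is natural, fiber homotopy invariant and additive for unions. Its composite with pull-back from $B$ is multiplication by $\chi(F)$. It vanishes if $F$ is closed of odd dimension.

We say that something holds \emph{virtually} if it holds after pulling back along a map $B'\to B$ which is injective on $H^{\le m}$, where $B'$ is a compact manifold homotopy equivalent to a complex of dimension $\le m$. Components of the base are treated one at a time. If a map $Y\to B$ is injective on $H^{\le m}$, then it virtually has a section up to homotopy. Indeed, some finite complex of dimension $\le m$ mapping to $Y$ carries preimages of a basis of $H_{\le m}(B)$, and we thicken it to a manifold. This applies, for example, to finite coverings and to acyclic maps.

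\section{Axioms}

A \emph{characteristic class} assigns $\tau(E)\in H^m(B)$ to each isomorphism class of admissible $G$-bundles with closed fibers, compatibly with pull-back. Since $m>0$, it vanishes on \emph{constant} bundles, meaning those pulled back from a point. An \emph{invariant} is a characteristic class satisfying the following two axioms.

\subsection{Additivity}
If $E=E_1\cup E_2$ is a union of admissible $G$-bundles along their common, possibly empty, vertical boundary, then
\[
\tau(E)=\tfrac12\tau(DE_1)+\tfrac12\tau(DE_2).
\]
This is the additivity axiom of \cite{I3}, in the form due to Bunke.

\subsection{Stability}
For every admissible $E$ with closed fibers,
\[
\tau(E\times S^2)=2\tau(E).
\]
Some axiom of this kind is needed, since additivity alone allows us to multiply $\tau$ by an arbitrary function of $\dim F$.

\subsection{Examples}
The covering and the stable vertical tangent bundle give a map $E\to BG\times BSO$. For $c\in H^m(BG\times BSO)$ let $c(E)$ be the pull-back of $c$, and put
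\[
M_c(E)=tr^E_B(c(E)).
\]
In the finite case $c$ is a polynomial in the Pontryagin classes.

In the finite case with $m=2k$, let $\cR_m$ be the space of real linear combinations $w=\sum_{\rho\in\Xi}w_\rho\,\rho$ with $w_{\bar\rho}=(-1)^kw_\rho$. Put
\[
\tau_w(E)=\sum w_\rho\,\tau_k(E;\rho),
\]
where $\tau_k(E;\rho)\in H^{2k}(B)$ is the higher FR torsion. If $m$ is odd or $V=0$ we set $\cR_m=0$.

There are two kinds of \emph{test bundles}. The first is the sphere bundle $S(\xi\oplus\RR)$ of an oriented vector bundle $\xi$ of even rank, with a $G$-covering pulled back from $B$. In the finite case we take this covering to be trivial. The second kind is used only in the finite case. For $g\in G$ of order $n$, it is the circle bundle
\[
C_g=S^{2m+1}/(\ZZ/n)\longrightarrow\CC P^m
\]
with the covering induced by $\ZZ/n\to G$, $1\mapsto g$.

\begin{theorem}\label{thm:exist}
The classes $M_c$ and $\tau_w$ are invariants. If $M_c$ vanishes on the test bundles $S(\xi\oplus\RR)$ then $c=0$. If $\tau_w$ vanishes on all $C_g$ then $w=0$.
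\end{theorem}

The proof is in Section \ref{sec:exist} and is independent of the sections in between.

\section{Statement}

\begin{theorem}[Main Theorem]\label{thm:main}
For every $m\ge1$, in both the finite and the unrestricted case, the map $(c,w)\mapsto M_c+\tau_w$ is an isomorphism from $H^m(BG\times BSO)\oplus\cR_m$ onto the space of invariants of degree $m$.
\end{theorem}

Since $M_c(C_g)=0$, Theorem \ref{thm:exist} gives injectivity. It also gives the following consequence of the Main Theorem.

\begin{cor}\label{cor:test}
An invariant which vanishes on the test bundles is zero. In the finite case it suffices to use the $C_g$ and the sphere bundles over oriented Grassmannians. These have simple fibers and simply connected bases.
\end{cor}

The axioms do not mix the parities of $\dim F$. So every invariant is the sum of an \emph{even} and an \emph{odd} invariant, each supported on fibers of that parity.

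\begin{cor}
Let $G=1$ and $V=\CC$. There are no nonzero invariants unless $m=4k$. In that degree the odd invariants are the multiples of the odd part of $\tau_{2k}$, and the even invariants are the classes $M_c$, $c\in H^{4k}(BSO)$. The invariant $M_c+a\tau_{2k}$ satisfies the transfer axiom if and only if $c$ is a multiple of the Chern character $ch_{4k}$.
\end{cor}

\begin{proof}
The space $\cR_m$ is one dimensional if $4\mid m$ and zero otherwise. The $M_c$ are even. An even invariant vanishes on $C_1$, so it has $w=0$. This proves the first two statements.

The transfer axiom says that $\tau_B(D)=\chi(S^n)\tau(E)+tr^E_B\tau_E(D)$ for oriented linear $S^n$ bundles $D\to E$. By \cite{I3} it holds for $\tau_{2k}$, and for $M_c$ with $c=ch_{4k}$. Suppose it holds for some $M_c$. Take $E=S(\xi\oplus\RR)$ and $D=E\times_BS(\eta\oplus\RR)$, with $\xi,\eta$ of even rank. We get $4c(\xi\oplus\eta)=4c(\xi)+4c(\eta)$. So $c$ is primitive, hence a multiple of $ch_{4k}$.
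\end{proof}

\begin{cor}
Suppose that a class as in Theorem \ref{thm:ohrt} is defined, and satisfies the axioms, whenever the twisted homology of the fiber is unipotent. Then the conclusion of that theorem holds for all such bundles.
\end{cor}

\begin{proof}
Fix the holonomy group $G$ and representation $V$. The difference between the two sides is an invariant. By Theorem \ref{thm:ohrt} it vanishes on the bundles in Corollary \ref{cor:test}.
\end{proof}

In the next statement the analytic torsion $\tau^{BL}_k$, the FR torsion $\tau^{IK}_k$ and $ch$ are normalized as in \cite{PZZ}.

\begin{cor}[higher Cheeger--M\"uller theorem]
Let $E\to B$ be a smooth bundle with closed oriented fibers. Let $\cF$ be a flat complex vector bundle on $E$ with finite holonomy, such that $H^*(F;\cF)$ is unipotent. Then for all $k\ge1$,
\[
\frac{2^{2k}(k!)^2}{(2k+1)!}\,\tau^{BL}_k(E;\cF)
=-\frac{k!}{(2\pi)^k}\,\tau^{IK}_k(E;\cF)
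+\frac{\zeta'(-k)\rk\cF}{2}\,tr^E_B\big(ch(T^vE)^{[2k]}\big).
\]
\end{cor}

\begin{proof}
It is proved in \cite{PZZ} that $\tau_k^{BL}$ is natural and satisfies the additivity and transfer axioms. So the difference of the two sides is an invariant for the holonomy representation of $\cF$. By \cite[Theorem 0.2]{PZZ} it vanishes when $F$ is simple and $\pi_1B$ is finite. Now apply Corollary \ref{cor:test}.
\end{proof}

\begin{remark}
As an illustration of the unrestricted case, let $G=GL_n(\CC)$ with the discrete topology and let $b$ be a Kamber--Tondeur class. Then $\sum(-1)^ib(H^i(F;\cF))$ is an invariant by Mayer--Vietoris. Its value on $S(\xi\oplus\RR)$ is $2b(\cF)$, so it equals $tr^E_B\,b(\cF)$. This is the index theorem of \cite{BL}.
\end{remark}

It remains to prove Theorem \ref{thm:exist} and the surjectivity in Theorem \ref{thm:main}.

\section{Extension to the boundary case}

\subsection{Gluing}
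Following \cite{I3}, we extend an invariant to all admissible $G$-bundles by
\[
\hat\tau(E)=\tfrac12\tau(DE)+\tfrac12\tau(\dv E).
\]
We check that Igusa's argument needs only our weaker axiom.

\begin{prop}\label{prop:glue}
We have $\hat\tau=\tau$ for closed fibers, and $\hat\tau(E\times I)=\hat\tau(E)$. If $E=E_1\cup E_2$, where $E_0=E_1\cap E_2$ is a codimension zero subbundle of both $\dv E_i$ and $E_0,E_1,E_2$ are admissible, then
\[
\hat\tau(E)=\hat\tau(E_1)+\hat\tau(E_2)-\hat\tau(E_0).
\]
\end{prop}

\begin{proof}
Suppose first that $E$ has closed fibers. Additivity with $E_2=\emptyset$ gives $\tau(E\sqcup E)=2\tau(E)$, which is the first claim. Cut $S^1$ into four arcs and assign them alternately to two pieces. Additivity gives $\tau(E\times S^1)=2\tau(E\times S^1)$, so $\tau(E\times S^1)=0$.

For general $E$ we have $D(E\times I)=\dv E\times D^2\cup E\times S^1$. Hence
\begin{equation}\label{eq:double}
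\tau(D(E\times I))=\tfrac12\tau(\dv E\times S^2)+\tfrac12\tau(DE\times S^1)=\tau(\dv E).
\end{equation}
Since $\dv(E\times I)=DE$, the second claim follows.

For the third, let $E_i'$ be the closure of $\dv E_i-E_0$ and let $E_i''=E_i\cup_{E_i'}E_i$. Then
\[
\dv E_i=E_i'\cup E_0,\quad \dv E=E_1'\cup E_2',\quad DE_i=E_i''\cup E_0\times I,\quad DE=E_1''\cup E_2''.
\]
Applying additivity to each of these unions, we find
\begin{align*}
\tau(\dv E_1)+\tau(\dv E_2)&=\tau(\dv E)+\tau(DE_0),\\
\tau(DE_1)+\tau(DE_2)&=\tau(DE)+\tau(D(E_0\times I)).
\end{align*}
Add the two equations and use \eqref{eq:double}.
\end{proof}

\subsection{Framed bundles}
A \emph{stage} is a compact connected codimension zero submanifold $X$ of a Euclidean space, with a principal $G$-covering and an oriented vector bundle $\gamma$. In the finite case we require that $X=X_G\times Y$. Here $X_G$ is a thickening of a finite skeleton of $BG$ of dimension $\ge2m+3$ and carries the covering, while $Y$ is simply connected and carries $\gamma$. Then $\pi_1X=G$ and $H^{\le m}(X)=H^{\le m}(Y)$. In both cases, every map from a finite complex to $BG\times BSO$ factors up to homotopy through a stage.

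A \emph{framed bundle over $X$} is a smooth bundle $W\to B$ of compact manifolds with $T^vW$ stably trivial, together with a homotopy class of maps $f:W\to X$. It is a $G$-bundle by means of $f$. A \emph{valuation} of degree $j>0$ is a natural class $t(W)\in H^j(B)$ of admissible framed bundles over $X$ which satisfies $t(W\times I)=t(W)$ and the gluing formula of Proposition \ref{prop:glue}. Every invariant $\tau$ gives a valuation
\[
\tau_X(W)=\hat\tau(D(f^*\gamma)),
\]
where $D(f^*\gamma)$ is the disk bundle, regarded as a bundle over $B$. We will deduce the Main Theorem from the following.

\begin{theorem}\label{thm:framed}
Every valuation of degree $m$ on a stage $X$ has the form $tr^W_B(f^*c)+(\tau_w)_X(W)$ with $c\in H^m(X)$ and $w\in\cR_m$.
\end{theorem}

Until this is proved we fix $X$, and all valuations have degree at most $m$.

\begin{lemma}\label{lem:pushout}
Let $W_1\leftarrow W_0\to W_2$ be fiberwise continuous maps of admissible framed bundles, and extend the maps to $X$ over the double mapping cylinder. Then the double mapping cylinder is fiber homotopy equivalent to an admissible framed bundle $W$ with $t(W)=t(W_1)+t(W_2)-t(W_0)$ for all valuations $t$.
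\end{lemma}

\begin{proof}
Choose stable framings. Multiply $W_1,W_2$ by cubes, so that they have the same large fiber dimension. Deform the two maps to fiberwise embeddings into the interiors. The normal bundles have large rank, so the framings trivialize them. We obtain codimension zero embeddings $W_0\times D^a\to W_i$ compatible with the framings. Put
\[
W=W_1\times[0,1]\ \cup\ W_0\times D^a\times[1,2]\ \cup\ W_2\times[2,3]
\]
and use the gluing formula twice.
\end{proof}

\section{Stabilization}

\subsection{Models}
Let $R=\Sigma^\infty_+\Omega X$. This is a connective ring spectrum with $\pi_0R=\ZZ[\pi_1X]$. A \emph{family} $Z$ is a parametrized spectrum over $B\times X$. Equivalently, it is a homotopy coherent local system of $R$-modules $Z_b$ on $B$. It is \emph{free} if $Z_b\simeq R^r$ for some finite $r$. Free families of rank $r$ are classified by maps $B\to BGL_r(R)$.

Let $W$ be an admissible framed bundle, with a fiberwise map $s:B\times X\to W$ and a homotopy from $fs$ to the projection. Then $W$ is a retractive space over $B\times X$. For $n\in\ZZ$ we call $(W,n)$ a \emph{model} of the family $Z=\Sigma^{-n}\Sigma^\infty_{B\times X}W$. We denote the model by $Z$ as well, and put
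\[
t(Z)=(-1)^nt(W).
\]
Note that $t(Z)$ depends on the model and not only on the family. Each $Z_b$ is a finite cell module. Admissibility of $W$ depends only on the family, since $H_*(W_b;V)=H_*(X;V)\oplus\pi_*(V\otimes_RZ_b)$. Constant free families have constant models, on which $t=0$. Changing $n$ gives models of all shifts of $Z$.

\begin{lemma}[cone lemma]\label{lem:cone}
Let $Z_1,Z_2$ be models. The cofiber of any map of families $Z_1\to Z_2$ has a model $Z$ with $t(Z)=t(Z_2)-t(Z_1)$ for all valuations $t$. In particular $Z_1\oplus Z_2$ has a model with value $t(Z_1)+t(Z_2)$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:pushout} for $B\times X\leftarrow W\to B\times X$ gives a fiberwise suspension $W'$ with $t(W')=-t(W)$. So $(W,n)$ may be replaced by $(W',n+1)$. As $W_1$ is homotopy finite relative to $B\times X$, after enough such replacements the given map is represented by a map of retractive spaces $W_1\to W_2$. Apply Lemma \ref{lem:pushout} to $B\times X\leftarrow W_1\to W_2$.
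\end{proof}

\subsection{Waldhausen's theorem}
Let $I,J$ be intervals and $X'=X\times J^q$. A \emph{partition} of $X'\times I$ is a compact codimension zero submanifold $M$ which contains a neighborhood of the bottom, misses the top, and has horizontal frontier near $\partial X'\times I$. The standard example is a collar of the bottom with $r$ trivially embedded $n$-handles. Let $\cP^n_r(X')$ be the space of smooth partitions related to this example by isotopies and by adding or removing $h$-cobordisms along the frontier.

There are three stabilization maps \cite{W1}. The first adds a constant handle. The second replaces $M$ by $M\times J$, up to a constant piece. The third raises $n$ by one and replaces $M$ by its suspension over $X$. Up to constant pieces, this is the union of $M\times J$ and a constant bundle along two copies of $M$. Let $\cP$ be the homotopy colimit over $r,q,n$. A family of partitions is a framed bundle and a retractive space, and its $n$-fold desuspension is a free family. This defines a map $\cP\to BGL(R)$.

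\begin{theorem}[Waldhausen \cite{W1,W2}; see also \cite{WJR}]\label{thm:wald}
There is a homotopy cartesian square
\[
\begin{CD}
\cP@>>>Q\\ @VVV@VVV\\ BGL(R)@>>>K
\end{CD}
\]
in which the lower map is the plus construction, and $Q$ is homotopy equivalent to a component of $\Omega^\infty\Sigma^\infty(X_+)$.
\end{theorem}

Here $K$ is a component of the algebraic $K$-theory space of $X$. It is an infinite loop space under direct sum. By the gluing formula, the first two stabilizations preserve $t(M)$ and the third changes its sign. Thus a homotopy class $B\to\cP$ with admissible monodromy is represented by a free model $(M,n)$, whose value $(-1)^nt(M)$ is well defined.

\begin{lemma}\label{lem:tubes}
\begin{enumerate}
\item If an admissible free family gives a null homotopic map $B\to K$, then its sum with some constant free family has a model.
\item For every free model $P$ there is a map $B\to\cP$ which has the same stable monodromy on $\pi_0$, and on which every valuation takes the value $t(P)$.
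\end{enumerate}
\end{lemma}

\begin{proof}
(1) The classifying map lifts to $\cP$ by Theorem \ref{thm:wald}.

(2) Let $P=(W,n)$. After suspending, we may assume that $n\ge3$ and that a basis of $\pi_0P_b$ is represented by a homotopy equivalence $X\vee\bigvee_rS^n\to W_b$. Multiply $W$ by a cube. As in Lemma \ref{lem:pushout}, deform $s$ to a framed codimension zero embedding $B\times X_1\to\dv W$, where $X_1$ is a slightly shrunken copy of $X\times J^a$.

For $q\gg a$, general position deforms $f$ to a fiberwise embedding
\[
W\longrightarrow B\times\operatorname{int}(X\times J^q)\times[0,1)
\]
which is standard on a collar of $B\times X_1$ and meets level $0$ only in $B\times X_1$. The framing trivializes its normal bundle, extending the standard trivialization on the collar. Let $M$ be the union of the tubular neighborhood $W\times D^{q-a}$ with $B\times X\times J^q\times[-1,0]$. This is a family of partitions, equivalent to $W$ as a retractive space. By the gluing formula $t(M)=t(W)$.

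It remains to see that a fiber $M_b$ lies in $\cP^n_r(X\times J^q)$. Represent the $r$ spheres by disjoint handles in $M_b$ attached to a collar of the bottom. This gives a partition $M_0\subset M_b$, and the inclusion is a homotopy equivalence. Since $q$ is large and the cylinder deforms to its bottom, $M_0$ is isotopic to the standard example. Both $M_0$ and $M_b$ are obtained from their frontiers by attaching handles of index at least $3$. Hence the region between them is an $h$-cobordism.
\end{proof}

\section{Reduction to free models}\label{sec:reduction}

\begin{theorem}\label{thm:reduction}
A valuation which vanishes on all free models is zero.
\end{theorem}

The proof consists in killing the lowest homotopy group of a model by mapping free models to it. Such maps need not exist over $B$, but we show that they exist virtually. The two cases require different arguments.

\subsection{The unrestricted case}
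The relation \eqref{eq:shear} below is a variant of a trick of Quillen \cite{Q}.

\begin{lemma}[first splitting principle]\label{lem:split1}
Let $V=0$ and let $Z$ be a model with connective fibers. Virtually, there are a free model $P$ and a map $P\to Z$ which is onto on $\pi_0$ of each fiber.
\end{lemma}

\begin{proof}
Let $\cS_b$ be the space of pairs consisting of a finitely generated free $R$-module and a map from it to $Z_b$:
\[
\cS_b=\coprod_r\operatorname{Map}_R(R^r,Z_b)_{hGL_r(R)}.
\]
Direct sum makes $b\mapsto\cS_b$ a local system of $E_\infty$ monoids. So there is a multiplicative spectral sequence with graded commutative $E_2$ term
\[
H^p(B;H_q(\cS_b;\QQ))\ \Longrightarrow\ H_{q-p}\big(\operatorname{holim}_BC_*(\cS_b;\QQ)\big).
\]
The section $b\mapsto(R,0)$ gives a permanent cycle $\theta\in E_2^{0,0}$.

The module $\pi_0Z_b$ is finitely generated, being the lowest homotopy group of a finite cell module. Let $x\in H_0(\cS_b)$ be the class of a map $u:R^r\to Z_b$ which is onto on $\pi_0$. Let $y$ be the class of any $v:R^l\to Z_b$. Then $v$ factors through $u$, so a shear automorphism of $R^r\oplus R^l$ carries $(u,v)$ to $(u,0)$. Therefore
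\begin{equation}\label{eq:shear}
xy=\theta^lx .
\end{equation}

Invert $\theta$ in the spectral sequence. By \eqref{eq:shear}, $e=\theta^{-r}x$ is idempotent and independent of $u$. In particular it is invariant under monodromy. For each differential $d$ we have $de=d(e^2)=2e\,de$. Multiplying by $e$ gives $e\,de=0$, hence $de=0$. Only finitely many differentials occur. So, for large $N$, the class $\theta^Nx$ is a permanent cycle already before inverting $\theta$. It is represented by a map of local systems of complexes $\QQ\to C_*(\cS_b;\QQ)$.

Let $\cS'_b\subset\cS_b$ be the union of the components of maps which are onto on $\pi_0$. It contains the component $\theta^Nx$. Projecting to the summand $C_*(\cS'_b;\QQ)$, we obtain a right inverse of the augmentation $C_*(\cS'_b;\QQ)\to\QQ$. Taking homotopy colimits over $B$, we see that the fibration $\cS'\to B$ is onto in rational homology. Thus it virtually has a section. This is a free family $P_1$ with a map to $Z$ which is onto on $\pi_0$.

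The map $BGL(R)\to K$ is acyclic. So the negative of the class of $P_1$ in $[B,K]$ is virtually the class of a free family $P_2$. By Lemma \ref{lem:tubes}, some $P=P_1\oplus P_2\oplus R^l$ has a model. Extend the map by zero.
\end{proof}

\subsection{The finite case}
The preceding argument gives no control of the monodromy. To keep admissibility we use the following fact.

\begin{lemma}\label{lem:efface}
Let $L$ be a local system of finitely generated abelian groups on $B$, and let $o\in H^j(B;L)$ with $j\ge2$. Virtually,
\[
o=\sum_{i=1}^na_i\cup o_i,\qquad a_i\in H^1(B;\ZZ),\quad o_i\in H^{j-1}(B;L).
\]
\end{lemma}

\begin{proof}
Take $n>m$. Over $B$ form the bundle with fiber $(S^1)^n\times K(L,j-1)^n$, which carries tautological classes $a_i,o_i$. Over its total space form the twisted $K(L,j-1)$ fibration $B_n$ with $k$-invariant $o-\sum a_i\cup o_i$. The formula holds on $B_n$. So it suffices to show that $H^{\le m}(B)\to H^{\le m}(B_n)$ is injective.

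Let $L^*=\Hom(L,\RR)$, and represent $o$ by a closed form. By the Hirsch lemma with local coefficients \cite{Su}, $H^*(B_n)$ is computed by the forms on $B$ with values in a flat bundle of free graded commutative algebras. The generators are the $a_i$, of degree $1$, and $y_i(\ell),z(\ell)$, of degree $j-1$ and linear in $\ell\in L^*$. The differential is the covariant derivative together with
\[
dz(\ell)=\langle\ell,o\rangle-\omega(\ell),\qquad \omega(\ell)=\sum_ia_i\,y_i(\ell).
\]

Let $GL_n(\RR)$ act on the $a_i$ by the standard representation, on the index of $y_i(\ell)$ by its dual, and trivially on $z(\ell)$. This action commutes with $d$ and is completely reducible. So the invariant subcomplex is a direct summand. An invariant of polynomial degree $p$ in the $a_i$ has polynomial degree $p$ in the $y_i$. For $p\le n$, the Cauchy formula identifies these invariants with the $p$th graded symmetric power of the span of the $\omega(\ell)$.

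Thus, through degree $m+1$, the invariant subcomplex is the complex of forms with values in the free graded commutative algebra on the $\omega(\ell)$ and $z(\ell)$. Filter this complex by the degree of forms on $B$. The Koszul differential $z(\ell)\mapsto-\omega(\ell)$ has cohomology $\RR$, so the complex has cohomology $H^*(B)$. This proves injectivity.
\end{proof}

\begin{lemma}[second splitting principle]\label{lem:split2}
In the finite case let $Z$ be a model with connective fibers, $P$ a free model, and $\phi:\pi_0P\to\pi_0Z$ a homomorphism of local systems of $\ZZ G$-modules. Virtually, there are a free model $P'$ and a map $P'\to Z$ whose image on $\pi_0$ is the image of $\phi$.
\end{lemma}

\begin{proof}
Since $X$ is compact and $\pi_1X$ is finite, each homotopy group of $R$ and of $Z_b$ is finitely generated. Write $Z_{\le i}$ for the fiberwise Postnikov truncation. Then $\phi$ is a map $P\to Z_{\le0}$. Suppose we have lifted it to $Z_{\le j-2}$, where $j\ge2$. The obstruction to the next lift is
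\[
o\in[P,\Sigma^jH\pi_{j-1}Z]=H^j\big(B;\Hom_{\ZZ G}(\pi_0P,\pi_{j-1}Z)\big).
\]
Virtually $o=\sum_{i=1}^na_i\cup o_i$. Each $a_i$ is a map $B\to S^1$, and so defines a map of families $a_i:P\to\Sigma P$ which is null on each fiber. In these terms $o=\pm\sum(\Sigma o_i)\circ a_i$.

Let $P'$ be the fiber of $(a_1,\dots,a_n):P\to\Sigma P^{\oplus n}$. It has a model by the cone lemma. Moreover $P'_b\simeq P_b^{\oplus(n+1)}$, the map $P'\to P$ is onto on $\pi_0$, and $o$ vanishes on $P'$. Replace $P$ by $P'$ and continue. For $j>m$ there are no obstructions, since the base has homotopy dimension at most $m$.
\end{proof}

We also need a supply of free models. For this, and again in Section \ref{sec:unique}, we use Borel's theorems. We write $SL_r$ for the group of matrices of reduced norm one, and $\mathsf E$ for the stable elementary group. The group $GL_r(A\otimes\CC)$ is a product of general linear groups. We say that an irreducible representation of it has \emph{degree $\le d$} if it occurs in a tensor product of at most $d$ standard representations of the factors and their duals.

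\begin{theorem}[Borel \cite{B1,B2}]\label{thm:borel}
\begin{enumerate}
\item The algebra $H^*(\mathsf E(\ZZ G))$ is generated by the Borel (Kamber--Tondeur) classes of the flat bundles given by the complex irreducible representations of $G$.
\item Let $r_1,r_2$ be the numbers of real and complex places of the center of $A$. For $j\ge1$, the rank of $K_{j+1}(\cO)$ is $r_1+r_2$ if $j\equiv0$ mod $4$, is $r_2$ if $j\equiv2$ mod $4$, and is $0$ otherwise. That is, it equals $\dim\cR_j$.
\item Given $d$ and $p_0$, the following holds for large $r$, all $p\le p_0$ and all arithmetic subgroups $\Gamma\subset SL_r(A)$. The group $H_p(\Gamma;\CC)$ is unchanged by passing to subgroups of finite index, and vanishes for $p=1$. If $T$ is irreducible of degree $\le d$ and nontrivial on $SL_r(A)$, then $H_p(\Gamma;T)=0$.
\end{enumerate}
\end{theorem}

The statements for semisimple algebras follow from those for simple algebras by the K\"unneth formula and passage to finite index. We will also use that the reduced norm on $K_1(\ZZ G)$ has finite kernel \cite{Ol}.

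\begin{lemma}\label{lem:supply}
In the finite case let $H$ be a local system of finitely generated $\ZZ G$-modules with $A\otimes_{\ZZ G}H$ unipotent. Virtually, there are a free model $P$ and a homomorphism $\pi_0P\to H$ with finite cokernel. If $H$ is finite, the homomorphism can be chosen to be onto.
\end{lemma}

\begin{proof}
A finite $H$ is constant on a finite covering, and then a constant $P$ will do.

In general, add a constant system to $H\otimes\QQ$ to make its fiber $\QQ G^r$. The monodromy preserves some lattice. So, on a finite covering, it is a homomorphism $\alpha:\pi_1B\to GL_r(\ZZ G)$. An integer multiple of the projection gives an equivariant map $\ZZ G^r\to H$ with finite cokernel. It remains to find a free model whose monodromy has $\alpha$ as a direct summand.

Let $\dagger$ denote transposition combined with $g\mapsto g^{-1}$, and put $\beta=\alpha\oplus(\alpha^\dagger)^{-1}$. A unitary representation $\rho$ of $G$ turns $\beta$ into the sum of a flat bundle and its conjugate dual. This sum is unipotent if $\rho\in\Xi$. For every $\rho$, its determinant has absolute value $1$ and its Borel classes vanish, since these change sign under conjugate duality \cite[\S I]{BL}. By Kronecker's theorem, the reduced norms of $\beta$ are roots of unity. So $\beta$ has finite image in $K_1(\ZZ G)$, and on a finite covering it takes values in $\mathsf E(\ZZ G)$. By Theorem \ref{thm:borel}(1), the map $B\to B\mathsf E(\ZZ G)$ is then zero on reduced cohomology.

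Let $R_G=\Sigma^\infty_+\Omega X_G$. The groups $\pi_iR_G$ are finite for $0<i\le2m+1$. Hence $\beta$ virtually lifts to $BGL_{2r}(R_G)$. For the same reason, $BGL(R_G)^+\to BGL(\ZZ G)^+$ is an isomorphism on $\pi_1$ and a rational isomorphism on $\pi_i$ for $i\le m+1$. So the map $B\to BGL(R_G)^+$ lifts to the universal cover, and the lift is zero on reduced cohomology. The target is an infinite loop space and $B$ is a finite complex, so this map has finite order. Take the corresponding multiple of the family, extend scalars from $R_G$ to $R$, and apply Lemma \ref{lem:tubes}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Let $t$ vanish on free models, and let $W$ be an admissible framed bundle. After equalizing dimensions with cubes, $W\sqcup(B\times X)$ gives a model $Z$ with $t(Z)=t(W)$. Suppose that the fibers of $Z$ have no homotopy below degree $a$, and have cells only in dimensions $\le d$. We may take $a\le d$, and we argue by induction on $d-a$. It suffices to prove that $t(Z)=0$ virtually.

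Suppose $a<d$. For any free model $P$ and any map $\Sigma^aP\to Z$, we may replace $Z$ by the cofiber. By the cone lemma this does not change $t(Z)$. It preserves the bounds $a,d$ and replaces $\pi_aZ$ by the cokernel of $\pi_0P\to\pi_aZ$. In the unrestricted case, Lemma \ref{lem:split1} makes this cokernel zero. In the finite case, $A\otimes_{\ZZ G}\pi_aZ=\pi_a(A\otimes_RZ)$ is unipotent. One application of Lemmas \ref{lem:supply} and \ref{lem:split2} makes $\pi_aZ$ finite, and a second makes it zero. So we can increase $a$.

Suppose $a=d$. The cellular chain complex of $Z_b$ over $\ZZ[\pi_1X]$ is finite and free, zero above degree $d$ and exact below it. So $\pi_dZ_b$, which is its top homology, is stably free. After adding a constant model it is free. By the Hurewicz theorem $\Sigma^{-d}Z$ is then a free model, and $t(Z)=0$.
\end{proof}

\section{Uniqueness}\label{sec:unique}

In the first three subsections we are in the finite case, and homology has complex coefficients.

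\subsection{Level structures}
Let $\Pi_r=\mathsf E(\ZZ G)\cap GL_r(\ZZ G)$. This is an arithmetic subgroup of $SL_r(A)\times SL_r(A')$. Put
\[
\Gamma_r=\Pi_r\cap SL_r(A),\qquad N_r=\Pi_r\cap SL_r(A'),\qquad\Lambda_r=\Pi_r/N_r .
\]
Then $\Gamma_r\times N_r$ has finite index in $\Pi_r$, and $\Gamma_r$ is normal of finite index in $\Lambda_r$. We take $r\ge3$, so that these arithmetic groups are Zariski dense. We also allow $r=\infty$, and write $\Lambda=\Lambda_\infty=\mathsf E(\cO)$.

Let $\wt Q,\wt K$ be the universal covers of $Q,K$. For $\Delta\subset\Pi_r$, let $\cB_r(\Delta)$ be the covering of $BGL_r(R)$ with fundamental group $\Delta$. Form the homotopy pullback
\[
\cP_r(\Delta)=\cB_r(\Delta)\times_{\wt K}\wt Q,\qquad\text{and put}\quad\cT=\cP_\infty(N_\infty).
\]
The group $\pi_1Q=\ZZ/2\oplus G^{ab}$ is finite. So $\cP_\infty(\Pi_\infty)$ is a finite covering of $\cP$, by Theorem \ref{thm:wald}. Its map to $\wt Q$ is acyclic.

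Suppose that $\Delta$ acts unipotently on $A^r$. Then every map from a compact manifold to $\cP_r(\Delta)$ has admissible monodromy, so a valuation $t$ defines a cohomology class on $\cP_r(\Delta)$. This class is invariant under the normalizer of $\Delta$ in $\Pi_r$, because covering transformations commute with the map to $\cP$.

We say that a $\Gamma_r$-module has \emph{degree $\le d$} if it has a finite filtration whose quotients are direct sums of irreducible representations of degree $\le d$. This class of modules is closed under subquotients and extensions.

\begin{lemma}\label{lem:degree}
For finite $r$, the $\Gamma_r$-module $H_q(\cP_r(N_r))$ has degree $\le2q$.
\end{lemma}

\begin{proof}
The space $\cB_r(1)$ is simply connected. For $i\ge2$, its $i$th homotopy group consists of the $r\times r$ matrices over $\pi_{i-1}R$, with $\Pi_r$ acting by conjugation. After tensoring with $\CC$, this is a sum of representations $\rho_1^{\oplus r}\otimes(\rho_2^{\oplus r})^*$, where $\rho_1,\rho_2$ are irreducible representations of $G$.

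Apply the Serre spectral sequences of the Postnikov tower. They show that, as a $\Gamma_r\times N_r$-module, $H_q(\cB_r(1))$ has a finite filtration whose quotients are sums of irreducibles $T\otimes T'$, with $T$ of degree $\le2q$. Since $H_p(N_r;T\otimes T')=T\otimes H_p(N_r;T')$, the spectral sequence of the covering shows that $H_q(\cB_r(N_r))$ has degree $\le2q$.

Finally, $\cP_r(N_r)\to\cB_r(N_r)$ is pulled back from the simply connected space $\wt K$ along a $\Gamma_r$-invariant map. So the $E^2$ term of its Serre spectral sequence is the tensor product of $H_*(\cB_r(N_r))$ with a trivial module.
\end{proof}

\subsection{Removing unipotent monodromy}

\begin{prop}\label{prop:unip}
A valuation $t$ whose class on $\cT$ is zero vanishes on all free models.
\end{prop}

\begin{proof}
Let $j\le m$ be the degree of $t$. By Lemma \ref{lem:tubes}(2), on a finite covering of $B$ a free model is given by a map $B\to\cP_r(\Pi_r)$ with $r$ finite. The monodromy acts trivially on the quotients of some flag of $A$-submodules of $A^r$. Increase $r$ by adding $A^{2m+1}$ to each quotient of the flag.

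Let $\mathbf U$ and $\mathbf L$ be the unipotent radical and a Levi factor of the stabilizer of this flag in $GL_r(A)$. Then $\mathbf L(\CC)$ is a product of general linear groups, each of size $>2m$. Put
\[
U=\mathbf U\cap\Gamma_r,\qquad\Gamma_L=[\mathbf L,\mathbf L]\cap\Gamma_r .
\]
The group $\Gamma_L$ is Zariski dense in $[\mathbf L,\mathbf L]$ and normalizes $U\times N_r$. On a further finite covering, $B$ lifts to $\cP_r(U\times N_r)$. So it suffices to show that $t$ vanishes on this space.

Consider the $\Gamma_L$-equivariant spectral sequence
\[
H_p\big(U;H_q(\cP_r(N_r))\big)\ \Longrightarrow\ H_{p+q}(\cP_r(U\times N_r)).
\]
The class $t$ is an invariant functional on the abutment, and by hypothesis it vanishes on filtration $0$. Suppose it is nonzero. Then the trivial $\Gamma_L$-module is a subquotient of $E^2_{p,j-p}$ for some $p>0$. By Lemma \ref{lem:degree}, it is a subquotient of $H_p(U;T)$ for some irreducible $T$ of degree $\le2(j-p)$. By van Est's theorem \cite{vE}, $H_p(U;T)=H_p(\mathfrak u;T)$, where $\mathfrak u$ is the complex Lie algebra of $\mathbf U$. By density, $H_p(\mathfrak u;T)$ then contains a one dimensional representation of $\mathbf L(\CC)$.

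The weight of this representation is an integer vector which is constant on each block of $\mathbf L(\CC)$. It is also a weight of $\bigwedge^p\mathfrak u\otimes T$, so the absolute values of its entries add up to at most $2j\le2m$. The blocks have size $>2m$. Hence the weight is zero.

By Kostant's theorem \cite[Theorem 5.14]{Ko}, the highest weights of the dual space $H^p(\mathfrak u;T^*)$ have the form $\sigma(\lambda+\delta)-\delta$. Here $\lambda$ is the highest weight of $T^*$, $\delta$ is half the sum of the positive roots, and $\sigma$ is a Weyl group element of length $p$. Both $\lambda+\delta$ and $\delta$ are dominant and regular. So such a weight can vanish only if $\sigma=1$. This contradicts $p>0$.
\end{proof}

\subsection{The invariant cohomology}
We write $\Sym$ for the free graded commutative algebra.

\begin{prop}\label{prop:bound}
The dimension of $H^m(\cT)^\Lambda$ is at most that of the degree $m$ part of $\Sym\big(\bigoplus_{j\ge1}(H^j(X)\oplus\cR_j)\big)$.
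\end{prop}

\begin{proof}
Fix $d$ and $p_0\ge1$, and let $r$ be large. We first claim that, on $\Lambda_r$-modules $H$ of degree $\le d$ over $\Gamma_r$, the functor of coinvariants is exact and
\begin{equation}\label{eq:coinv}
H_p(\Lambda_r;H)\xrightarrow{\ \cong\ }H_p(\Lambda_r)\otimes H_{\Lambda_r}\qquad(p<p_0).
\end{equation}
By Theorem \ref{thm:borel}(3), $H_1(\Gamma_r;H)=0$ for all $H$ of degree $\le d$. So $H\mapsto H_{\Gamma_r}$ is exact. The mapping cone of $C_*(\Gamma_r;H)\to C_*(\Gamma_r;H_{\Gamma_r})$ is therefore an exact functor of $H$. By the same theorem it is acyclic through degree $p_0$ for irreducible $H$, and hence for all $H$ of degree $\le d$. This proves the claim with $\Gamma_r$ in place of $\Lambda_r$. Now take coinvariants for the finite group $\Lambda_r/\Gamma_r$, which acts trivially on $H_p(\Gamma_r)$.

Let $\Phi$ be the homotopy fiber of $\wt Q\to\wt K\to B\Lambda^+$. There is a map of fibration sequences
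\[
\begin{CD}
\cT@>>>\cP_\infty(\Pi_\infty)@>>>B\Lambda\\
@VVV@VVV@VVV\\
\Phi@>>>\wt Q@>>>B\Lambda^+ .
\end{CD}
\]
The middle and right vertical maps are acyclic. Pulling the lower row back to $B\Lambda$, we get a relative spectral sequence
\[
E^2_{p,q}=H_p(\Lambda;H_q(\Phi,\cT))\ \Longrightarrow\ 0 .
\]
The action on $H_*(\Phi)$ is trivial. So $H_q(\Phi,\cP_r(N_r))$ has degree $\le2q$, by Lemma \ref{lem:degree}. Taking the colimit of \eqref{eq:coinv} over $r$ gives $E^2_{p,q}=H_p(\Lambda)\otimes H_q(\Phi,\cT)_\Lambda$. If some row were nonzero, then the term $E^2_{0,q}$ of the lowest such row would survive. So $H_*(\Phi,\cT)_\Lambda=0$. By exactness of coinvariants, $H_*(\cT)_\Lambda\cong H_*(\Phi)$.

The fibration $\Omega B\Lambda^+\to\Phi\to\wt Q$ shows that
\[
\dim H_m(\Phi)\le\dim H_m(\wt Q\times\Omega B\Lambda^+).
\]
The space on the right is a connected H-space whose $j$th homotopy group has rank $\dim H^j(X)+\rk K_{j+1}(\cO)$. Its homology is free graded commutative on its homotopy. Apply Theorem \ref{thm:borel}(2).
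\end{proof}

\subsection{Counting valuations}
We now treat both cases together. In the unrestricted case put $\cT=\cP$ and $\Lambda=1$. Then Proposition \ref{prop:unip} holds by Lemma \ref{lem:tubes}(2), and Proposition \ref{prop:bound} holds because $\cP\to Q$ is acyclic.

\begin{proof}[Proof of Theorem \ref{thm:framed}]
Let $\cV$ be the graded space of valuations of degrees $1,\dots,m$. By Theorem \ref{thm:reduction} and Proposition \ref{prop:unip}, it embeds in $H^*(\cT)^\Lambda$. We claim that
\[
\Sym(\cV)\longrightarrow H^*(\cT)^\Lambda
\]
is injective in degrees $\le m$.

Call a free model $P$ \emph{special} if $A\otimes_{\ZZ G}\pi_0P$ is constant; in the unrestricted case all free models are special. Maps to $\cT$ give special models, and by Lemma \ref{lem:tubes}(2) special models virtually give maps to $\cT$. So an element of degree $\le m$ lies in the kernel exactly when it vanishes on all special models.

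Suppose that $h\neq0$ is such an element, of least degree. Let $P_1,P_2$ be special models over $B_1,B_2$. By the cone lemma, $P_1\oplus P_2$ has a special model over $B_1\times B_2$ on which every valuation takes the value $t(P_1)\times1+1\times t(P_2)$. Evaluate $h$ on this model. We find that the reduced coproduct of $h$, for the Hopf algebra structure in which $\cV$ is primitive, vanishes on all pairs $P_1,P_2$. By minimality and the K\"unneth formula, the reduced coproduct is zero. Thus $h$ is primitive, and in characteristic zero this means $h\in\cV$. This is a contradiction, and the claim is proved.

Let $\cK\subset\cV$ consist of the valuations $tr^W_B(f^*c)+(\tau_w)_X$, with $c\in H^j(X)$, $w\in\cR_j$ and $1\le j\le m$. Suppose that one of these is zero. In the finite case each $C_g$ is a framed bundle over $X_G\times\{pt\}$, and its transfer is zero. So $w=0$ by Theorem \ref{thm:exist}. Evaluating on the bundle with one point fibers over $X$, or over $Y$ in the finite case, then gives $c=0$. Hence $\cK^j\cong H^j(X)\oplus\cR_j$.

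By the claim and Proposition \ref{prop:bound},
\[
\dim\Sym(\cV)^m\le\dim\Sym(\cK)^m<\infty .
\]
Since $\cK\subset\cV$, this forces $\cV^m=\cK^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau$ be an invariant. For each stage $X$, Theorem \ref{thm:framed} gives $c_X$ and $w$ with $\tau_X=tr(f^*c_X)+(\tau_w)_X$. In the finite case $\tau_w(C_g)=\tau(C_g)$ for all $g$, so $w$ does not depend on $X$. Subtracting $\tau_w$, we may assume that $w=0$.

Consider oriented linear disk bundles $D(\xi)\to B$ with a $G$-covering pulled back from $B$, which in the finite case we take to be trivial. The class $\hat\tau(D(\xi))$ is natural and is unchanged when $\xi$ is replaced by $\xi\oplus\RR$. So it is given by a universal class $c\in H^m(BG\times BSO)$. Evaluating $\tau_X$ on one point fibers over $X$, or over $Y$, shows that $c_X$ is the pull-back of $c$.

Now let $E$ be admissible with closed fibers. Choose a stage $X$ and a map $u:E\to X$ which induces the covering and the stable class of $T^vE$. Let $\nu$ be a complement of $u^*\gamma$. Then $W=D(\nu)$ is a framed bundle over $X$, and $D(f^*\gamma)$ is the product of $E$ with a disk. Therefore
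\[
\tau(E)=\tau_X(W)=tr^W_B(f^*c_X)=tr^E_B(c(E))=M_c(E).\qedhere
\]
\end{proof}

\section{Existence}\label{sec:exist}

We finish by proving Theorem \ref{thm:exist}.

\subsection{Transfer classes}
Define $M_c$ by the same formula when the fibers have boundary. Since $c$ is stable, $c(E)$ restricts to $c(\dv E)$. For $E=E_1\cup_{E_0}E_2$ with $E_0=\dv E_i$, additivity of the transfer gives
\[
M_c(E)=M_c(E_1)+M_c(E_2)-M_c(E_0),\qquad M_c(DE_i)=2M_c(E_i)-M_c(E_0).
\]
These imply the additivity axiom. Stability holds because $TS^2$ is stably trivial and $\chi(S^2)=2$. On a test bundle, $M_c(S(\xi\oplus\RR))$ is twice the pull-back of $c$ to $B$. These values determine $c$.

\subsection{Higher FR torsion}
We use the following results of Igusa \cite{I1,I2}, which are collected in \cite[\S3]{Oh}.

\begin{theorem}
Let $\rho$ be a unitary representation of a finite group $G$, with character $\chi_\rho$, and let $k\ge1$. The class $\tau_k(E;\rho)$ is defined when $H_*(F;\rho)$ is unipotent. It is natural, additive in $\rho$, and satisfies the additivity and stability axioms. If $g$ has order $n$ and $x$ generates $H^2(\CC P^m;\ZZ)$, then
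\[
\tau_k(C_g;\rho)=\pm\frac{n^k}{k!}\operatorname{Re}\Big(i^{-k}\sum_{j\ge1}\frac{\chi_\rho(g^j)}{j^{k+1}}\Big)x^k,
\]
with a sign which does not depend on $\rho$.
\end{theorem}

The last formula is the polylogarithm formula for circle bundles, summed over the eigenvalues of $\rho(g)$.

It follows that $\tau_w$ is an invariant for $w\in\cR_{2k}$. Put $\chi_w=\sum w_\rho\chi_\rho$. The condition $w_{\bar\rho}=(-1)^kw_\rho$ says that $i^{-k}\chi_w$ is real. So, if $\tau_w$ vanishes on every $C_g$, then
\[
\psi(g):=\sum_{j\ge1}\chi_w(g^j)\,j^{-k-1}=0\qquad\text{for all }g\in G.
\]
These series converge absolutely, and M\"obius inversion gives
\[
\chi_w(g)=\sum_{l\ge1}\mu(l)\,l^{-k-1}\psi(g^l)=0 .
\]
Irreducible characters are linearly independent, so $w=0$. This proves Theorem \ref{thm:exist}, and with it the Main Theorem.

\end{document}
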